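\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\id}{\mathrm{id}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
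\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\newcommand{\br}{\bar{r}}
\newcommand{\act}{\triangleleft}
\newcommand{\imet}{(\cdot,\cdot)}
\newcommand{\ricci}{\mathrm{Ricci}}
\newcommand{\scal}{\mathrm{scal}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Holonomy and rigidity of quantum Hermitian spaces]{Holonomy and rigidity\\ of quantum Hermitian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantum analogue of Berger's holonomy theorem for irreducible almost Hermitian geometries over algebras with trivial centre. The calculus is required to be outer and of classical dimension, but no symmetry, structure group or deformation parameter is assumed.
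We show that the holonomy is either an ordinary compact group, or the $q$-deformed holonomy of a Hermitian symmetric space.
In the second case the geometry is automatically Kähler--Einstein, with parallel curvature given by a closed formula.
If the space is also closed and positively curved, with connected holonomy, then it arises from an ergodic action of a Drinfeld--Jimbo quantum group.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}
In the quantum Riemannian geometry of Beggs and Majid \cite{BM20}, a space is described by an algebra $\cB$, a differential calculus $\Om^\bullet$ and a quantum metric $g \in \Om^1 \ot_\cB \Om^1$.
Levi-Civita connections and the Riemann and Ricci tensors all make sense in this language, but they usually have to be found one example at a time.

Among the best behaved curved examples are the irreducible quantum flag manifolds, with the calculi of Heckenberger and Kolb \cite{HK06}.
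They deform the compact Hermitian symmetric spaces and motivate the non-commutative Kähler geometry of \cite{OB17}.
For quantum projective spaces, Matassa constructed the Levi-Civita connection in \cite{Mat21}. He proved in \cite{Mat22} that its curvature is a bimodule map and that the metric is Einstein, and asked whether the generalized braiding satisfies the braid equation.
For all irreducible quantum flag manifolds, the connection was obtained in \cite{BGKO}, and the Einstein condition for $q$ close to $1$ in \cite{Mat26}.

All of these works start from a quantum group.
This leaves a basic question unanswered: are there other geometries of the same kind, such as $q$-analogues of Kähler manifolds which are not symmetric, or not Einstein?
The closest results that we know of are those of Hawkins \cite{Haw04,Haw07}. He found strong obstructions to deforming a compact Riemannian manifold, but worked at the semiclassical level and with a volume condition which excludes the quantum $2$-sphere.
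Here we answer the question for irreducible geometries with trivial centre, working directly with the non-commutative algebra.

\subsection*{Quantum Hermitian spaces}
We consider a $*$-algebra $\cB$ with trivial centre, a calculus with a factorizable almost complex structure $\Om^1 = \Om_+ \oplus \Om_-$, and a positive symmetric quantum metric $g = g_{+-} + g_{-+}$.
We ask that no part of the differential is inner, that the bimodule $\Om_+$ is irreducible, and that there are non-zero $(n,0)$-forms, where $n$ is the rank of $\Om_+$.
We call this an \emph{irreducible quantum Hermitian space}, see Definition~\ref{def:main}.
Integrability, the Kähler condition and the existence of a connection are not among the assumptions.

The tensor powers of $\Om^1$, with all bimodule maps between them, generate a category $\cC$. We call it the \emph{holonomy category}.
Applying the inverse metric gives two positive numbers
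\[
\nu_+ := \imet(g_{+-}), \qquad \nu_- := \imet(g_{-+}).
\]
Classically both equal $n$. For quantum projective space they are $q^{\mp(n+1)}[n]_q$.

\subsection*{Results}
Our first result determines the holonomy (Theorem~\ref{thm:holonomy}).

\begin{theorem*}
If $\nu_+ = \nu_-$, then $\cC$ is the representation category of a compact subgroup of $U(n)$.
If $\nu_+ \neq \nu_-$, then there are a compact Hermitian symmetric space $G/L$ and a positive number $q \neq 1$ such that $\cC$ is the $q$-deformed representation category of a finite extension of $L$.
\end{theorem*}

So the root system and the parameter $q$ are produced by the axioms.
In the second case the local geometry is then fixed up to one real constant (Section~\ref{sec:curvature}).

\begin{theorem*}
Suppose that $\nu_+ \neq \nu_-$.
Then the almost complex structure is integrable and $\kappa = \wedge(g_{+-})$ is closed.
There is exactly one bimodule connection on $\Om^1$. It is Levi-Civita, and its generalized braiding $\sigma$ satisfies the braid equation.
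Its curvature is a parallel bimodule map, and for some $\lambda \in \mathbb{R}$ and a suitable splitting of the wedge product we have
\[
R_\nabla(\omega) = \lambda \big( \sigma^{[2]}(\omega \ot \kappa) - \kappa \ot \omega \big), \qquad
\ricci = \lambda \, \frac{\nu_- - \nu_+}{\nu_- + \nu_+} \, g.
\]
\end{theorem*}

Here $\sigma^{[2]}$ is the extension of $\sigma$ to two-forms.
As special cases we obtain the braid equation asked for in \cite{Mat22}, and the Einstein condition of \cite{Mat26} for all $0<q<1$.
Our last result is global (Theorem~\ref{thm:global}).

\begin{theorem*}
Suppose moreover that the holonomy is connected, and that the space is closed and positively curved.
Then $\cB$ is the algebra of $U_q(\fl)$-invariants in a $*$-algebra $\cA$ with an ergodic coaction of $\bbC_q[G]$, and the differential of $\cB$ is induced by this coaction.
\end{theorem*}

The quantum flag manifolds correspond to $\cA = \bbC_q[G]$.
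We do not classify the ergodic coactions themselves. We also do not treat reducible geometries or algebras with non-trivial centre.

The main point of the proofs is that the commutation relations between $\Om_+$ and $\Om_-$ force $\cC$ to carry a \emph{self-adjoint} braiding.
A positivity argument shows that such a braiding is the monodromy of Knizhnik--Zamolodchikov equations, for a compact group $K$ and a tensor $t \in \fk \ot \fk$.
The existence of $(n,0)$-forms then becomes the first Bianchi identity for $t$, and Cartan's theory applies.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes conventions and states the results that we quote.
Section~\ref{sec:spaces} introduces quantum Hermitian spaces and their holonomy categories.
The braiding is constructed in Section~\ref{sec:braiding} and classified in Section~\ref{sec:holonomy}.
Section~\ref{sec:curvature} deals with the connection and its curvature, and Section~\ref{sec:global} with the quantum group symmetry.
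Appendix~\ref{sec:KZ} contains the analytic part of the argument.

\section{Preliminaries}
\label{sec:prelim}

In this section we collect what we need about quantum groups, tensor categories and connections.
All C*-tensor categories have simple unit and are closed under direct sums and subobjects.

\subsection{Quantum groups}
Let $\fg$ be a complex semisimple Lie algebra, with invariant form normalized so that short roots have squared length $2$. Let $q>0$ with $q \neq 1$.
We use $U_q(\fg)$ as in \cite{Jan96}, with $q_i = q^{(\alpha_i,\alpha_i)/2}$ and
\[
\Delta(E_i) = E_i \ot 1 + K_i \ot E_i, \quad
\Delta(F_i) = F_i \ot K_i^{-1} + 1 \ot F_i, \quad
E_i^* = F_i K_i.
\]
The braiding is $\mathrm{flip} \circ \cR$, where $\cR^* = \cR_{21}$. For vectors of weights $\mu$ and $\mu'$ we have
\begin{equation}
\label{eq:R}
\cR(v \ot w) = q^{(\mu,\mu')} v \ot w + \cdots,
\end{equation}
and the omitted terms have lower weight in the first leg and higher weight in the second.

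We write a Hermitian symmetric space of compact type as $G/L$, with $G$ adjoint. The complexified Lie algebra decomposes as $\fg = \fu^- \oplus \fl \oplus \fu^+$.
Let $t_\fl \in \fl \ot \fl$ be the tensor dual to the restriction of the invariant form.
If $G$ is simple, then $\fl$ is obtained by removing a long simple root $\alpha_s$, and $\fu^+$ is a simple $\fl$-module of lowest weight $\alpha_s$.
We denote by $\Rep L_q$ the braided category of finite-dimensional unitary $U_q(\fl)$-modules with weights in the root lattice of $\fg$.

\subsection{Drinfeld categories}
For self-adjoint matrices $a$ and $b$, consider the equation
\begin{equation}
\label{eq:fuchs}
G'(x) = \frac{1}{\pi i} \Big( \frac{a}{x} + \frac{b}{x-1} \Big) G(x), \qquad 0<x<1.
\end{equation}
It has unique solutions with $G_0 \sim x^{a/\pi i}$ at $0$ and $G_1 \sim (1-x)^{b/\pi i}$ at $1$. The matrix $\Phi(a,b) = G_1^{-1} G_0$ is constant and unitary.

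Let $K$ be a compact Lie group with Lie algebra $\fk$. Let $z \in K$ be central with $z^2=1$, and let $t \in \fk \ot \fk$ be symmetric and $K$-invariant.
The \emph{Drinfeld category} $\cD(K,z,t)$ is $\Rep K$ with associator $\Phi(t_{12},t_{23})$ and braiding $\mathrm{flip}_z \circ e^t$, where $\mathrm{flip}_z$ is the flip graded by $z$, see \cite{Dri90,Dri91}.
We omit $z$ when $z=1$.
We use the following three theorems.
\begin{itemize}
\item (Doplicher--Roberts \cite{DR89}, see also \cite{Mug07}.) A rigid C*-tensor category with a unitary symmetry is unitarily equivalent to $\Rep K$ with $\mathrm{flip}_z$, for some compact group $K$ and some $z$ as above.
\item (Kazhdan--Lusztig \cite{KL94}, in the unitary form of \cite{NT10}.) For $q = e^\hbar$, there is a unitary braided equivalence $\cD(L,\hbar t_\fl) \simeq \Rep L_q$ preserving highest weights. Here one applies the cited theorem to each simple factor of $\fl$. The centre contributes the same bicharacter to both sides.
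\item (Etingof--Penneys \cite[Theorem 1.1]{EP}.) In a semisimple braided category with simple unit, a simple object $X$ has a dual provided that the unit is a summand of some $Y \ot X$ and $\dim\End(X^{\ot k}) < k!$ for some $k$. In particular Drinfeld categories are rigid.
\end{itemize}

\subsection{Bimodule connections}
Let $\Om^\bullet$ be a differential calculus over $\cB$, generated by $\cB$ and $\diff\cB$, and write $\Om = \Om^1$. Tensor products of bimodules are over $\cB$.
A \emph{bimodule connection} on $X$ is a left connection $\nabla: X \to \Om \ot X$ such that
\[
\nabla(xb) = \nabla(x) b + \sigma_X(x \ot \diff b)
\]
for a bimodule map $\sigma_X: X \ot \Om \to \Om \ot X$.
The bimodule $\cB$ carries the connection $\diff$. Tensor products carry the connection
\begin{equation}
\label{eq:tensor}
\nabla(x \ot y) = \nabla x \ot y + (\sigma_X \ot \id)(x \ot \nabla y),
\end{equation}
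for which $\sigma_{X \ot Y} = (\sigma_X \ot \id)(\id \ot \sigma_Y)$.
A bimodule map $T$ is \emph{parallel} if $\nabla T = (\id \ot T) \nabla$.
A bimodule connection on $\Om$ is \emph{Levi-Civita} for $g$ if $\wedge \nabla = \diff$ and $\nabla g = 0$.
The curvature is $R = (\diff \ot \id - (\wedge \ot \id)(\id \ot \nabla)) \nabla$.

\section{Quantum Hermitian spaces}
\label{sec:spaces}

In this section we state our assumptions and attach a rigid C*-tensor category to them.

\subsection{Definition}
A \emph{quantum metric} is an element $g \in \Om \ot \Om$ for which there is a bimodule map $\imet: \Om \ot \Om \to \cB$ with
\[
(\imet \ot \id)(\omega \ot g) = \omega = (\id \ot \imet)(g \ot \omega).
\]
It is necessarily central \cite[Lemma 1.16]{BM20}.
From now on $\Hom$ and $\End$ of bimodules refer to bimodule maps.

\begin{definition}
\label{def:main}
An \emph{irreducible quantum Hermitian space} of dimension $n \geq 1$ is a triple $(\cB,\Om^\bullet,g)$ with the following properties.
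\begin{enumerate}
\item[(H1)] $\cB$ is a unital $*$-subalgebra of a C*-algebra, and its centre is $\bbC$.
\item[(H2)] $\Om^\bullet$ is a differential $*$-calculus, with an algebra bigrading which refines the degree and satisfies $(\Om^{(a,b)})^* = \Om^{(b,a)}$. Put $\Om_+ = \Om^{(1,0)}$ and $\Om_- = \Om^{(0,1)}$. The maps $\wedge: \Om_\pm \ot \Om_\mp \to \Om^{(1,1)}$ are bijective, and $\wedge: \Om \ot \Om \to \Om^2$ splits as a bimodule map.
\item[(H3)] $g = g_{+-} + g_{-+}$ is a quantum metric with $\wedge(g) = 0$. It is positive, meaning that $g_{+-} = \sum_i e_i \ot e_i^*$ and $g_{-+} = \sum_j f_j \ot f_j^*$ for some $e_i \in \Om_+$ and $f_j \in \Om_-$.
\item[(H4)] If $p \in \End(\Om)$ and $\zeta \in \Om$ satisfy $p(\diff b) = b\zeta - \zeta b$ for all $b \in \cB$, then $p=0$.
\item[(H5)] We have $\End(\Om_+) = \bbC$ and $\Om^{(n,0)} \neq 0$, and $\dim \End(\Om_+^{\ot k}) \leq n^{2k}$ for all $k$.
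\end{enumerate}
\end{definition}

Condition (H4) says that the calculus is \emph{outer}. It holds for ordinary manifolds, and excludes finite difference calculi.
The growth bound in (H5) is a way of saying that $\Om_+$ has rank at most $n$ which does not refer to points.
In Section~\ref{sec:flags} we check all the conditions for the irreducible quantum flag manifolds.

\subsection{The holonomy category}
Let $\cC$ be the category of direct summands of finite sums of the bimodules $\Om^{\ot k}$, with all bimodule maps.
A \emph{word} is a tensor product of copies of $\Om_+$ and $\Om_-$. Its \emph{degree} is the number of factors $\Om_+$ minus the number of factors $\Om_-$.
Put
\[
(x_1 \ot \cdots \ot x_k)^\dagger = x_k^* \ot \cdots \ot x_1^*,
\]
and write $\bar X$ for the image of a word $X$ under $\dagger$.
We regard $g_{+-}$ and $g_{-+}$ as morphisms
\[
r: \cB \to \Om_+ \ot \Om_-, \qquad \br: \cB \to \Om_- \ot \Om_+.
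\]

The form of $g$ implies that $\imet$ vanishes on $\Om_\pm \ot \Om_\pm$.
Since $g^\dagger = g$ and the inverse metric is unique, we also have $(\omega,\eta)^* = (\eta^*,\omega^*)$.
Extend $\imet$ to $\Om^{\ot k} \ot \Om^{\ot k}$ by nested contraction, and set $\langle x,y \rangle = (x,y^\dagger)$.
This pairing is Hermitian and left linear in $x$, and satisfies $\langle xb,y \rangle = \langle x,yb^* \rangle$.
The next lemma adapts a standard argument, compare \cite{LR97}. It uses only (H1)--(H3).

\begin{lemma}
\label{lem:category}
With adjoints taken with respect to $\langle \cdot,\cdot \rangle$, the category $\cC$ is a rigid C*-tensor category with finite-dimensional morphism spaces.
The maps $r^*$ and $\br^*$ are the two components of $\imet$, and $(r,\br)$ solves the conjugate equations.
\end{lemma}

\begin{proof}
Write $g = \sum_a \omega_a \ot \omega_a^*$, and let $w_I$ run over the $k$-fold tensor products of the $\omega_a$. Put $u_I = w_I^\dagger$.
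The element $\sum_I w_I \ot u_I$ is central, and
\[
x = \sum_I \langle x,u_I \rangle u_I = \sum_I w_I (u_I,x), \qquad x \in \Om^{\ot k}.
\]
The first identity gives $\langle x,x \rangle = \sum_I \langle x,u_I \rangle \langle x,u_I \rangle^*$, so the pairing is positive definite.
It also shows that a morphism $T$ has the adjoint $T^* y = \sum_I \langle y,Tu_I \rangle u_I$. The adjoint is again a bimodule map, and $(S \ot T)^* = S^* \ot T^*$.

Let $X$ be a finite direct sum of tensor powers, and take the union of the above families.
Sending $T$ to the matrix $(\langle Tu_I,u_J \rangle)$ over $\cB$ defines a C*-norm on $\End(X)$.
On the other hand $\sum_I \langle Tw_I,Tw_I \rangle$ is central, hence a scalar $\|T\|_2^2$, and $\|\cdot\|_2$ comes from an inner product.
Clearly $\|T\|_2 \leq \mathrm{const} \cdot \|T\|$. The reverse estimate follows from $Tu_J = \sum_I (Tw_I)(u_I,u_J)$ and the Cauchy--Schwarz inequality.
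So the completion of $\End(X)$ is a reflexive C*-algebra, and is therefore finite-dimensional.

Finally, for $f \in \Om_-$ and $e \in \Om_+$ we have $\langle f \ot e, g_{-+} \rangle = \sum_j (f,(e,f_j) f_j^*) = (f,e)$, and similarly for $g_{+-}$.
The conjugate equations are then the defining identities of a quantum metric.
\end{proof}

In particular $\nu_+ = r^* r$ and $\nu_- = \br^* \br$ are positive numbers.

\section{The generalized braiding}
\label{sec:braiding}

In this section we construct a bimodule connection on $\Om$. We then show that its generalized braiding gives rise to a self-adjoint braiding on $\cC$.

\subsection{Construction of the connection}
By (H2) there is a unique isomorphism $\tau: \Om_+ \ot \Om_- \to \Om_- \ot \Om_+$ with $\wedge \tau = -\wedge$.
From $\wedge(y^\dagger) = -\wedge(y)^*$ and $\wedge(g)=0$ we get
\begin{equation}
\label{eq:tau}
\tau(y^\dagger) = \tau(y)^\dagger, \qquad \tau r = \br.
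\end{equation}
The connection below is the sum of two Chern connections, in the sense of \cite{BM17}. The same construction is used in \cite{BGKO}.
We write $\sigma = \sigma_\Om$, and $\sigma_{ab}$ for its restriction to $\Om_a \ot \Om_b$.

\begin{lemma}
\label{lem:connection}
There is a bimodule connection $\nabla$ on $\Om$ which preserves $\Om_\pm$, with $\sigma_{+-} = \tau$, $\sigma_{-+} = \tau^{-1}$ and
\begin{equation}
\label{eq:sigma}
\begin{split}
\sigma_{++} &= (r^* \ot \id \ot \id)(\id \ot \tau \ot \id)(\id \ot \id \ot \br), \\
\sigma_{--} &= (\br^* \ot \id \ot \id)(\id \ot \tau^{-1} \ot \id)(\id \ot \id \ot r).
\end{split}
\end{equation}
The maps $\sigma_{++}$ and $\sigma_{--}$ are self-adjoint, and
\begin{equation}
\label{eq:ptrace}
(\id \ot r^*)(\sigma_{++} \ot \id)(\id \ot r) = \id.
\end{equation}
\end{lemma}

\begin{proof}
\textit{The connection.}
We write $\diff b = \partial b + \bar\partial b$ and $\nabla = \nabla^+ + \nabla^-$, according to the type of the first leg.
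For $e \in \Om_+$, let $\nabla^- e \in \Om_- \ot \Om_+$ be the element whose wedge product is the $(1,1)$-part of $\diff e$. Define $\nabla^+ f$ for $f \in \Om_-$ in the same way.
The Leibniz rule for $\diff$ gives the required Leibniz rules, with braidings $\tau$ and $\tau^{-1}$.

Next put $P(e,f) = \partial (e,f) - (r^* \ot \id)(e \ot \tau \nabla^+ f)$. The rules just obtained give
\begin{gather*}
P(e,fb) = P(e,f) b, \qquad P(be,f) = bP(e,f) + \partial b \, (e,f), \\
P(eb,f) = P(e,bf) + (r^* \ot \id)(e \ot \tau(\partial b \ot f)).
\end{gather*}
As $g_{-+}$ is central, $\nabla^+ e = \sum_j P(e,f_j) \ot f_j^*$ satisfies the Leibniz rules for $\partial$, with braiding $\sigma_{++}$.
Exchanging $+$ and $-$ defines $\nabla^-$ on $\Om_-$.

\textit{Self-adjointness.}
For $x_1,\dots,x_4 \in \Om_+$, formula \eqref{eq:sigma} gives
\[
\langle \sigma(x_1 \ot x_2), x_3 \ot x_4 \rangle = (r^* \ot r^*)(x_1 \ot \tau(x_2 \ot x_4^*) \ot x_3^*).
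\]
By \eqref{eq:tau}, applying $*$ to the right-hand side exchanges $(x_1,x_2)$ with $(x_3,x_4)$. So $\sigma_{++}$ is self-adjoint, and likewise $\sigma_{--}$.
Finally, the left-hand side of \eqref{eq:ptrace} equals $(r^* \ot \id)(\id \ot \tau r)$, which is the identity because $\tau r = \br$.
\end{proof}

\subsection{Naturality}
Outerness enters only through the next lemma.

\begin{lemma}
\label{lem:outer}
Let $S: X \to Y$ be a left module map between objects of $\cC$. Suppose that $S(xb) - S(x)b = \Psi(x \ot \diff b)$ for a bimodule map $\Psi: X \ot \Om \to Y$. Then $\Psi = 0$.
\end{lemma}

\begin{proof}
Let $\sum_i x^i \ot x_i \in X^\vee \ot X$ be a coevaluation element for a dual $X^\vee$ of $X$. Put
\[
\zeta = \sum_i x^i \ot S(x_i), \qquad \hat\Psi(\omega) = \sum_i x^i \ot \Psi(x_i \ot \omega).
\]
Centrality of the coevaluation gives $b\zeta - \zeta b = \hat\Psi(\diff b)$.
Applying $\hat\Psi^*$ and using (H4), we obtain $\hat\Psi^* \hat\Psi = 0$. Hence $\hat\Psi = 0$, and so $\Psi = 0$.
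\end{proof}

We equip all words with the connections \eqref{eq:tensor}.

\begin{proposition}
\label{prop:natural}
Let $T: X \to Y$ be a morphism between words. Then $\sigma_Y(T \ot \id) = (\id \ot T)\sigma_X$, and $\nabla T - (\id \ot T)\nabla$ is a bimodule map.
Moreover $\wedge(\id + \sigma) = 0$, the torsion $\wedge\nabla - \diff$ is a bimodule map, and on $X \ot \Om \ot \Om$ we have
\begin{equation}
\label{eq:braid}
(\sigma \ot \id)(\id \ot \sigma_X)(\sigma_X \ot \id) = (\id \ot \sigma_X)(\sigma_X \ot \id)(\id \ot \sigma).
\end{equation}
In particular $\sigma$ satisfies the braid equation.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:outer} to $\nabla T - (\id \ot T)\nabla$, for which $\Psi = \sigma_Y(T \ot \id) - (\id \ot T)\sigma_X$.
Then apply it to the torsion, for which $\Psi = \wedge(\id+\sigma)$. Here $\Om^2$ is an object of $\cC$ by (H2).
Identity \eqref{eq:braid} is the first claim for $T = \sigma_X$, and the braid equation is the case $X = \Om$.
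\end{proof}

\subsection{A self-adjoint braiding}
By Proposition~\ref{prop:natural}, the components $\sigma_{X,\pm}: X \ot \Om_\pm \to \Om_\pm \ot X$ of $\sigma_X$ are natural and multiplicative in $X$.
Since $\cC$ is rigid they are invertible, so they are half-braidings.
In subscripts we abbreviate $\Om_\pm$ to $\pm$.

\begin{proposition}
\label{prop:selfadjoint}
The category $\cC$ has a braiding $c$ such that
\[
c_{X,Y}^* = c_{Y,X}, \qquad \sigma_{X,+} = c_{X,+}, \qquad \sigma_{X,-} = c_{-,X}^{-1}.
\]
The operators $M_{X,Y} = c_{Y,X} c_{X,Y}$ are positive, and
\begin{equation}
\label{eq:Mr}
M_{+,-} \, r = \frac{\nu_+}{\nu_-} \, r, \qquad M_{-,+} \, \br = \frac{\nu_+}{\nu_-} \, \br.
\end{equation}
\end{proposition}

\begin{proof}
Put $c_{X,+} = \sigma_{X,+}$. Let $c_{X,-}$ be the dual half-braiding on $\Om_-$, which is given by
\[
c_{X,-}^{-1} = (\br^* \ot \id \ot \id)(\id \ot c_{X,+} \ot \id)(\id \ot \id \ot r).
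\]
Tensor products of these define $c_{X,Y}$ for all words $Y$. These maps are natural in $X$ and satisfy both hexagon identities.

By \eqref{eq:sigma} we have $c_{+,+} = \sigma_{++}$ and $c_{-,-} = \sigma_{--}^{-1}$, and both are self-adjoint.
Using self-adjointness of $\sigma_{++}$, formula \eqref{eq:sigma} and the conjugate equations, we get
\[
(c_{+,-}^{-1})^* = (\id \ot \id \ot r^*)(\id \ot \sigma_{++} \ot \id)(\br \ot \id \ot \id) = \tau = c_{-,+}^{-1}.
\]
So $c_{X,Y}^* = c_{Y,X}$ holds on the generators, and hence on all words.
Naturality in $Y$ now follows by taking adjoints, and $c$ extends to a braiding of $\cC$.
The identity $\sigma_{X,-} = c_{-,X}^{-1}$ holds for $X = \Om_\pm$ by the above, and therefore in general.

We have $c_{-,+} \br = r$ by \eqref{eq:tau}.
Since $\Om_+$ is simple, $c_{+,-} r$ is a multiple of $\br$. The multiple is $\nu_+/\nu_-$, because $\br^* c_{+,-} r = (c_{-,+}\br)^* r = \nu_+$. This proves \eqref{eq:Mr}.
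\end{proof}

\subsection{Quantum flag manifolds}
\label{sec:flags}
Let $\cB$ be an irreducible quantum flag manifold of complex dimension $n$, with $0<q<1$ and the Heckenberger--Kolb calculus.
We check that it fits into our setting. This is not used in the proofs of the general results.

The representation attached to the open Schubert cell is faithful and irreducible \cite{NT12}, which gives (H1).
For (H2) see \cite{HK06,BGKO}.
In terms of the usual generators, the Fubini--Study metric of \cite{Mat21} is a combination with positive coefficients of the elements
\[
\partial p^{ij} \ot (\partial p^{ij})^* + \bar\partial p^{ij} \ot (\bar\partial p^{ij})^*.
\]
It is symmetric, and it is invertible by \cite[Theorem 6.12]{BGKO}. This gives (H3).

Let $\cB^+$ be the kernel of the counit. Since $\cB^+\Om = \Om\cB^+$, the assignment $X \mapsto X/\cB^+ X$ is a tensor functor from $\cC$ to vector spaces.
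It is faithful by Lemma~\ref{lem:category}, which gives the growth bound in (H5). Also $\Om^{(n,0)} \neq 0$ by \cite{HK06}.
Commutators vanish in $\Om/\cB^+\Om$, while the classes of the $\diff b$ span it. This gives (H4).

By \cite[Proposition 3.11]{HK06}, the functor sends $\tau$ to a multiple of a braiding of $U_q(\fl)$-modules. By \eqref{eq:sigma} it sends $\sigma_{++}$ to a multiple of the opposite braiding.
The matrix entries of these two maps generate the action of $U_q(\fl)$ on the simple module $\Om_+/\cB^+\Om_+$.
By Proposition~\ref{prop:natural} they commute with the image of $\End(\Om_+)$, so that $\End(\Om_+) = \bbC$.
Finally $\sigma_{++}^2 \neq \id$, so these examples belong to the second case of the next theorem.

\section{Classification of the holonomy}
\label{sec:holonomy}

In this section we identify the braided category $(\cC,c)$.
We rely on Theorem~\ref{thm:KZ} of the appendix, which realizes a self-adjoint braiding in a Drinfeld category.

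\begin{theorem}
\label{thm:holonomy}
Let $(\cB,\Om^\bullet,g)$ be an irreducible quantum Hermitian space of dimension $n$.
There are a compact group $K \subset U(n)$, acting irreducibly on $V = \bbC^n$, and a unitary braided equivalence $\cC \simeq \cD(K,t)$ sending $\Om_+$ to $V$.
Exactly one of the following holds.
\begin{enumerate}
\item We have $\nu_+ = \nu_-$. Then $t = 0$ and $\sigma^2 = \id$.
\item We have $\nu_+ \neq \nu_-$. Then there is a power $G/L$ of an irreducible Hermitian symmetric space of compact type such that the identity component of $K$ is $L$, acting on $V = \fu^+$. Moreover $t = \hbar t_\fl$ for a real number $\hbar \neq 0$, and
\begin{equation}
\label{eq:q}
\nu_-/\nu_+ = q^{2C_V}, \qquad q = e^\hbar,
\end{equation}
where $C_V>0$ is the eigenvalue on $V$ of the Casimir element defined by $t_\fl$.
If $K$ is connected, then $G$ is simple and $\cC \simeq \Rep L_q$.
\end{enumerate}
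In both cases $\ker(\wedge) = \im(\id+\sigma)$ on $\Om \ot \Om$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:selfadjoint} and Theorem~\ref{thm:KZ} we have $\cC \simeq \cD(K,z,t)$. The bimodule $\Om_+$ corresponds to a faithful irreducible $K$-module $V$.
Let $N = \dim V$, and note that $z = \pm 1$ on $V$.

\textit{The parity.}
For $0 \leq u \leq 1$ consider the braiding on $V \ot V$ in $\cD(K,z,ut)$. Let $p(u)$ be its partial trace as in \eqref{eq:ptrace}, computed with the fixed morphism $r$ and the associators of this category.
It depends continuously on $u$. It is real, since the braiding is self-adjoint and the associators are unitary.
It never vanishes, since in a rigid braided category it is a non-zero multiple of the twist of $V$.
Now $p(1) = 1$ by \eqref{eq:ptrace}, while $p(0)$ has the sign of $z$. Hence $z = 1$.

\textit{The rank is at most $n$.}
By Schur--Weyl duality, $\dim\End_{U(N)}(V^{\ot k})$ is at least $N^{2k}$ divided by a polynomial in $k$.
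This algebra is contained in $\End_K(V^{\ot k})$, so (H5) gives $N \leq n$.

\textit{The top form.}
Let $\sigma_i$ denote $\sigma_{++}$ acting in positions $i,i+1$ of $\Om_+^{\ot n}$, and put $W = \bigcap_i \ker(\id+\sigma_i)$.
By self-adjointness, the orthogonal complement of $W$ is $\sum_i \im(\id+\sigma_i)$, which is killed by the wedge product.
As $\Om^{(n,0)} \neq 0$, we conclude that $W \neq 0$.

The braid group acts on $W$ by the sign character. So the logarithms of the operators $M_{X,Y}$, for adjacent groups of factors $X$ and $Y$, vanish on $W$.
By Remark~\ref{rem:sign}, the corresponding submodule of $V^{\ot n}$ consists of antisymmetric tensors killed by $t_{12}$.
It follows that $N = n$ and that $W$ corresponds to $\Lambda^n V$.
The contractions of $\Lambda^n V$ with $n-2$ covectors span $\Lambda^2 V$, and therefore
\begin{equation}
\label{eq:bianchi}
t|_{\Lambda^2 V} = 0.
\end{equation}
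For $n=1$ this holds trivially.

\textit{The two-forms.}
By \eqref{eq:bianchi}, the map $\sigma_{++} = \mathrm{flip} \circ e^t$ is $-1$ on $\Lambda^2 V$ and positive on $S^2 V$.
Suppose that $\wedge$ kills a non-zero subobject $U \subset \Lambda^2 V$. Then $U \ot V^{\ot(n-2)}$ projects onto $\Lambda^n V$, and we get $\Om^{(n,0)} = 0$, which is excluded.
So $\ker(\wedge) = \im(\id+\sigma)$ on $\Om_+ \ot \Om_+$.
The same follows on $\Om_- \ot \Om_-$ by applying $\dagger$, and it holds on the mixed terms by the definition of $\tau$.

\textit{The symmetric space.}
If $t=0$, then $c$ is a symmetry. Hence $\sigma^2 = \id$, and $\nu_+ = \nu_-$ by \eqref{eq:Mr}.
Suppose now that $t = \sum_a t_a \ot t^a \neq 0$. For $x \in V$ and $\xi \in V^*$ put
\[
[x,\xi] = \sum_a \xi(t_a x) \, t^a \in \fk_\bbC.
\]
This map is $K$-equivariant and non-zero. Equation \eqref{eq:bianchi} says that $[x,\xi]y = [y,\xi]x$, which is the first Bianchi identity.
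So we have a $K$-invariant Kähler curvature tensor on $V$ with values in $\fk$.

By Cartan's construction, it is the curvature tensor of a simply connected Hermitian symmetric space on which $K$ acts by holomorphic isometries fixing the origin (see \cite{Hel78} for the facts on symmetric spaces used here).
Since $V$ is irreducible, there is no flat factor, and $K$ permutes the irreducible factors transitively.
In the absence of a flat factor, the values of the curvature tensor span the full isotropy algebra. This algebra is therefore $\fk$.
Passing to the compact dual if necessary, we obtain $G/L$ as in the statement.
Its curvature tensor is given by the same formula with $t_\fl$ in place of $t$, so $t = \hbar t_\fl$ with $\hbar \neq 0$.

On the invariant vector of $V \ot V^*$, the tensor $t_\fl$ acts by $-C_V$. Comparing $M = e^{2t}$ with \eqref{eq:Mr} gives \eqref{eq:q}, and in particular $\nu_+ \neq \nu_-$.
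If $K$ is connected there is only one factor, and the Kazhdan--Lusztig theorem applies.
\end{proof}

We call $K$ the \emph{holonomy group}.

\begin{corollary}
\label{cor:degree}
If $\nu_+ \neq \nu_-$, there are no non-zero bimodule maps between words of different degrees.
\end{corollary}

\begin{proof}
The group $L$ contains the circle acting on $\fu^+$ by scalars.
\end{proof}

\section{Riemann and Ricci tensors}
\label{sec:curvature}

For the rest of the main text we assume that $\nu_+ \neq \nu_-$.
In this section we show that $\nabla$ is the Levi-Civita connection of a Kähler--Einstein metric, and we compute its curvature.

\subsection{The Levi-Civita connection}
Corollary~\ref{cor:degree} now plays the role that a central element of $U_q(\fl)$ plays for covariant maps in \cite{BGKO}.

\begin{theorem}
\label{thm:LC}
Every morphism between words is parallel, and $\nabla$ is the only bimodule connection on $\Om$ and on each word.
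It is Levi-Civita, the almost complex structure is integrable, and $\kappa = \wedge(g_{+-})$ is closed.
For $x$ in a word $X$ and $\omega \in \Om$ we have
\begin{equation}
\label{eq:real}
\nabla(x^\dagger) = \sigma_{\bar X}\big((\nabla x)^\dagger\big), \qquad
\sigma_X(x \ot \omega)^\dagger = \sigma_{\bar X}^{-1}(\omega^* \ot x^\dagger).
\end{equation}
\end{theorem}

\begin{proof}
Let $T: X \to Y$ be a non-zero morphism between words. Then $X$ and $Y$ have the same degree.
By Proposition~\ref{prop:natural}, $\nabla T - (\id \ot T)\nabla$ is a morphism $X \to \Om \ot Y$, so it vanishes by Corollary~\ref{cor:degree}.
In particular $\nabla g_{+-} = \nabla g_{-+} = 0$.
The torsion is a morphism from odd to even degrees, so it also vanishes.
The same argument applies to the difference of two bimodule connections, which is a morphism by Lemma~\ref{lem:outer}.

We get $\diff\Om_\pm = \wedge\nabla\Om_\pm \subset \Om \wedge \Om_\pm$, which is integrability.
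From $\wedge\nabla = \diff$ and $\wedge\sigma = -\wedge$ it follows that $\diff\kappa$ is the wedge product of $\nabla g_{+-}$, hence zero.

Finally, $x^\dagger \mapsto (\nabla x)^\dagger$ is a right bimodule connection on $\bar X$, with invertible generalized braiding $\dagger \sigma_X \dagger$.
Composing it with the inverse of this map gives a left bimodule connection. Uniqueness then gives \eqref{eq:real}.
\end{proof}

\subsection{The Riemann tensor}
By \eqref{eq:braid}, the map $(\id \ot \sigma_X)(\sigma_X \ot \id)$ sends $X \ot \im(\id+\sigma)$ to $\im(\id+\sigma) \ot X$.
By Theorem~\ref{thm:holonomy} it therefore descends to a map $\sigma_X^{[2]}: X \ot \Om^2 \to \Om^2 \ot X$.

\begin{theorem}
\label{thm:riemann}
There is a unique $\lambda \in \mathbb{R}$ such that the curvature of every word $X$ is
\begin{equation}
\label{eq:riemann}
R_X(x) = \lambda \big( \sigma_X^{[2]}(x \ot \kappa) - \kappa \ot x \big).
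\end{equation}
In particular the Riemann tensor is a parallel bimodule map.
\end{theorem}

\begin{proof}
\textit{The Leibniz rule.}
Since $\wedge\nabla = \diff$ and $\wedge\sigma = -\wedge$, we have $R_X = (\wedge \ot \id)\nabla^2$, where the second derivative is taken in $\Om \ot X$.
Differentiating \eqref{eq:tensor}, and using that $\sigma_X$ is parallel, we get
\[
\begin{split}
\nabla^2(x \ot y) = {} & \nabla^2 x \ot y + ((\id+\sigma) \ot \id \ot \id)(\id \ot \sigma_X \ot \id)(\nabla x \ot \nabla y) \\
& + (\id \ot \sigma_X \ot \id)(\sigma_X \ot \id \ot \id)(x \ot \nabla^2 y).
\end{split}
\]
The wedge product kills the middle term, so that
\begin{equation}
\label{eq:leibniz}
R_{X \ot Y}(x \ot y) = R_X(x) \ot y + (\sigma_X^{[2]} \ot \id)(x \ot R_Y(y)).
\end{equation}
Taking $Y = \cB$ shows that $R_X$ is a bimodule map.
By Theorem~\ref{thm:LC} it is parallel and natural in $X$. By Corollary~\ref{cor:degree} it takes values in $\Om^{(1,1)} \ot X$.

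\textit{Reformulation.}
Write $R_X = (\wedge \ot \id)\rho_X$ with $\rho_X: X \to \Om_+ \ot \Om_- \ot X$. It is equivalent to know
\[
a_X = (\br^* \ot \id \ot \id)(\id \ot \rho_X) \in \End(\Om_- \ot X).
\]
Naturality of $c$ gives $(\br^* \ot \id)(\id \ot c_{X,+}) = (\id \ot \br^*)(c_{X,-}^{-1} \ot \id)$.
Together with Proposition~\ref{prop:selfadjoint}, this turns \eqref{eq:leibniz} into
\begin{equation}
\label{eq:a}
a_{X \ot Y} = a_X \ot \id + (c_{-,X}^{-1} \ot \id)(\id \ot a_Y)(c_{X,-}^{-1} \ot \id).
\end{equation}
In the same way, the claim \eqref{eq:riemann} becomes $a_X = \lambda(J_X - \id)$, where $J_X = M_{-,X}^{-1}$.

\textit{Solving the equation.}
On threefold tensor products write $c_1 = c \ot \id$ and $c_2 = \id \ot c$. Let $a$ and $J = c_1^{-2}$ act on the first two factors.
By naturality of the braiding,
\[
\id \ot a_Y = (c_2 c_1)^{-1} a (c_2 c_1) = (c_1 c_2) a (c_1 c_2)^{-1}.
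\]
So \eqref{eq:a} can be written in two ways, namely
\[
a_{X \ot Y} = a + J c_2^{-1} a c_2 = a + c_2 a c_2^{-1} J.
\]
Naturality of $a$ gives $c_2 \, a_{X \ot Y} = a_{Y \ot X} \, c_2$.
Inserting the first expression on the left and the second on the right, we obtain on $\Om_- \ot X \ot Y$ the identity
\[
(J - \id) \, c_2^{-1} a c_2 = a \, c_2^{-1} (J - \id) c_2.
\]
Now take the standard partial trace $\Tr_Y$ over the last factor.
For $S \in \End(\Om_- \ot Y)$, naturality gives $\Tr_Y(c_2^{-1}(S \ot \id)c_2) = \Tr_Y(S) \ot \id$. Moreover $\Tr_Y(S)$ is a scalar, as $\Om_-$ is simple. Hence
\[
\Tr_Y(a_Y) \, (J_X - \id) = \Tr_Y(J_Y - \id) \, a_X.
\]

Choose $Y = \Om$. The standard trace is spherical, so $\Tr(M_{-,+}^{-1}) = \Tr(M_{-,-})$, and
\[
\Tr(J_\Om - \id) = \Tr(M_{-,-} + M_{-,-}^{-1} - 2).
\]
This is strictly positive, because $M_{-,-}$ is positive and is not the identity.
We conclude that $a_X = \lambda(J_X - \id)$ for a unique $\lambda \in \bbC$ independent of $X$.

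\textit{Reality.}
Applying \eqref{eq:real} twice gives
\[
\nabla^2(x^\dagger) = (\id \ot \sigma_{\bar X})(\sigma_{\bar X} \ot \id)(\id \ot \sigma)\big((\nabla^2 x)^\dagger\big).
\]
Therefore $R_{\bar X}(x^\dagger) = \sigma_{\bar X}^{[2]}(R_X(x)^\dagger)$, where $(\beta \ot x)^\dagger = x^\dagger \ot \beta^*$ for $\beta \in \Om^2$.
By \eqref{eq:real} and $\kappa^* = -\kappa$, the bracket in \eqref{eq:riemann} satisfies the same identity. Hence $\lambda$ is real.
\end{proof}

\subsection{The Einstein condition}
The Ricci tensor depends on a splitting $\boldsymbol{s}$ of the wedge product. Following \cite{BM20}, we set
\[
\ricci = (\imet \ot \id \ot \id)(\id \ot \boldsymbol{s} \ot \id)(\id \ot R_\Om)(g), \qquad \scal = \imet(\ricci).
\]
Only the restriction of $\boldsymbol{s}$ to $\Om^{(1,1)}$ matters here. We use the family introduced in \cite{Mat22}, namely
\[
\boldsymbol{s}(\wedge y) = u y - (1-u)\tau(y), \qquad y \in \Om_+ \ot \Om_-.
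\]

\begin{theorem}
\label{thm:einstein}
For $u = \nu_+/(\nu_+ + \nu_-)$ we have
\[
\ricci = \lambda \, \frac{\nu_- - \nu_+}{\nu_- + \nu_+} \, g, \qquad \scal = \lambda(\nu_- - \nu_+).
\]
If $\lambda \neq 0$, this is the only value of $u$ for which $\wedge(\ricci) = 0$.
\end{theorem}

\begin{proof}
The inverse metric vanishes on $\Om_\pm \ot \Om_\pm$. So the contribution of $g_{-+}$ to the Ricci tensor is
\[
u \, a_{\Om_+}(g_{-+}) = u\lambda(M_{-,+}^{-1} - \id)(g_{-+}).
\]
For the contribution of $g_{+-}$ we use \eqref{eq:riemann}, \eqref{eq:braid} and $\tau r = \br$, which give
\[
(\tau \ot \id)\rho_X = \lambda \big( (\id \ot c_{X,+})(c_{-,X}^{-1} \ot \id)(\id \ot \br) - \br \ot \id \big).
\]
By naturality, $(r^* \ot \id)(\id \ot c_{-,X}^{-1}) = (\id \ot r^*)(c_{+,X} \ot \id)$.
Hence contracting the first leg with $r^*$ gives $\lambda(M_{+,X} - \id)$, and the contribution is $-(1-u)\lambda(M_{+,-} - \id)(g_{+-})$.
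By \eqref{eq:Mr} the sum of the two terms is
\[
\ricci = \lambda(\nu_- - \nu_+) \Big( \frac{1-u}{\nu_-} \, g_{+-} + \frac{u}{\nu_+} \, g_{-+} \Big).
\]
All claims follow, since $\wedge(g_{+-}) = -\wedge(g_{-+}) \neq 0$.
\end{proof}

\begin{remark}
For quantum projective space the theorem gives $u = (1+q^{2n+2})^{-1}$, which is the value found in \cite{Mat22}.
The Einstein constant and the scalar curvature computed there both correspond to $\lambda = -q^{1-n}/(q-q^{-1})$.
With these conventions the Fubini--Study metric has $\scal<0$. Accordingly, we call a space \emph{positively curved} when $\scal<0$.
\end{remark}

\section{Quantum group symmetry}
\label{sec:global}

In this section we show that the covariant derivatives of a closed, positively curved space generate an action of $U_q(\fg)$.
The construction is related to the quantum frame bundles of \cite{Maj99a} and to the double bosonization of \cite{Maj99b}.

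\begin{definition}
We call the space \emph{closed} if the following conditions hold.
\begin{enumerate}
\item[(C1)] There is a faithful state $\psi$ on $\cB$ with $\psi(\imet\nabla\omega) = 0$ for all $\omega \in \Om$.
\item[(C2)] The kernel of $\diff$ on $\cB$ is $\bbC$.
\item[(C3)] The eigenspaces of the Laplacian $\imet\nabla\diff$ are finite-dimensional and span $\cB$.
\end{enumerate}
\end{definition}

These express the divergence theorem, connectedness and discreteness of the spectrum.
They hold for quantum projective spaces, with $\psi$ the Haar state (see \cite{DOS20} for the spectrum).

\begin{theorem}
\label{thm:global}
Suppose that the space is closed and positively curved, with connected holonomy group. Let $G/L$ and $q$ be as in Theorem~\ref{thm:holonomy}.
Then there is a right $U_q(\fg)$-module $*$-algebra $\cA$ such that:
\begin{enumerate}
\item the action comes from an ergodic coaction of $\bbC_q[G]$;
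\item $\cB$ is the subalgebra of $U_q(\fl)$-invariants, and $\Om_\pm$ are the bimodules associated with $\cA$ and the $U_q(\fl)$-modules $V_\pm$ which deform $\fu^\pm$;
\item the components of $\partial$ and $\bar\partial$ are given by the action of the adjoint $U_q(\fl)$-modules generated by $F_s K_s$ and $E_s$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{The frame algebra}
We identify morphisms in $\cC$ and in $\Rep L_q$. For a word $X$, let $V_X$ be the corresponding tensor product of the modules $V_\pm$.
Let $\cA$ be spanned by bilinear symbols $[x,\phi]$, with $x \in X$ and $\phi \in V_X^*$, subject to $[Tx,\phi] = [x,\phi \circ T]$ for all morphisms $T$. Define
\[
[x,\phi][y,\phi'] = [x \ot y,\phi \ot \phi'], \quad
[x,\phi] \act h = [x,\phi \act h], \quad
[x,\phi]^* = [x^\dagger,\phi^\dagger].
\]
Here $(\phi \act h)(v) = \phi(hv)$ and $\phi^\dagger(v^\dagger) = \overline{\phi(v)}$.
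The maps $\dagger: V_\pm \to V_\mp$ are determined by $r^*$ and $\br^*$ through $(v,w^\dagger) = \langle v,w \rangle$, just as for the bimodules.

This is the usual reconstruction of an algebra from a unitary tensor functor, see \cite{Nes14}.
It gives a right $U_q(\fl)$-module $*$-algebra, which is the direct sum of the spaces $X \ot_\bbC V_X^*$ over the simple objects of $\cC$.
In particular its invariant part is $\cB$, and part (2) of the theorem holds.
The projection $\mathbb{E}: \cA \to \cB$ sends $aa^*$, for $a \neq 0$, to a non-zero sum of elements of the form $bb^*$.

Since all morphisms are parallel, each $\zeta \in V_\pm^*$ defines an operator on $\cA$ by
\[
D_\zeta [x,\phi] = [\nabla^\pm x, \zeta \ot \phi].
\]
These operators are equivariant, in the sense that
\begin{equation}
\label{eq:equivariance}
(D_\zeta a) \act h = D_{\zeta \act h_{(1)}}(a \act h_{(2)}), \qquad h \in U_q(\fl).
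\end{equation}
Let $\xi \in V_+^*$ be dual to a lowest weight vector, which has weight $\alpha_s$. Then $\eta = \xi^\dagger$ is dual to a highest weight vector of $V_-$, and $\varrho = (\xi \ot \eta)(r)$ is positive.
We say that $a$ has weight $\mu$ if $a \act K_i = q^{(\alpha_i,\mu)} a$ for all $i$, and similarly for functionals.

\begin{lemma}
\label{lem:D}
For $a,a' \in \cA$, with $a$ of weight $\mu$, and for $D \in \{D_\xi,D_\eta\}$, we have
\begin{gather*}
D(aa') = D(a)a' + q^{(\alpha_s,\mu)} a D(a'), \qquad (D_\xi a)^* = q^{(\alpha_s,\mu)} D_\eta(a^*), \\
D_\xi(D_\eta a) - q_s^{-2} D_\eta(D_\xi a) = \lambda\varrho \, (q^{2(\alpha_s,\mu)} - 1) a.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\phi \in V_X^*$ have weight $\mu$. Since $\xi$ and $\eta$ are extremal, Proposition~\ref{prop:selfadjoint} and \eqref{eq:R} give
\begin{equation}
\label{eq:extremal}
(\xi \ot \phi)\sigma_{X,+} = q^{(\alpha_s,\mu)} \phi \ot \xi, \qquad
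(\eta \ot \phi)\sigma_{X,-} = q^{(\alpha_s,\mu)} \phi \ot \eta.
\end{equation}
The first two claims now follow from \eqref{eq:tensor} and \eqref{eq:real}.
For the third, note that
\[
\rho_X = \nabla^+\nabla^- - (\tau^{-1} \ot \id)\nabla^-\nabla^+,
\]
and that $(\xi \ot \eta)\tau^{-1} = q_s^{-2} \eta \ot \xi$ by \eqref{eq:extremal}.
So for $a = [x,\phi]$ the left-hand side is $[\rho_X(x), \xi \ot \eta \ot \phi]$.
Inserting \eqref{eq:riemann} and using \eqref{eq:extremal} twice gives the result.
\end{proof}

\subsection{The Drinfeld--Jimbo relations}
By \eqref{eq:q} and Theorem~\ref{thm:einstein}, the condition $\scal<0$ is equivalent to $\lambda(q_s - q_s^{-1})<0$.
So there is $\beta>0$ with $-\beta^2 q_s^{-2} \lambda\varrho = (q_s - q_s^{-1})^{-1}$. We define
\[
a \act F_s K_s = \beta D_\xi a, \qquad a \act E_s = -\beta q_s^{-2} D_\eta a.
\]

\begin{proposition}
These formulae make $\cA$ a right $U_q(\fg)$-module $*$-algebra.
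\end{proposition}

\begin{proof}
The relations with the $K_i$ are clear.
Lemma~\ref{lem:D} gives the coproducts of $E_s$ and $F_sK_s$, and the relation
\[
[E_s,F_s] = \frac{K_s - K_s^{-1}}{q_s - q_s^{-1}}.
\]
It also gives $(a \act F_sK_s)^* = -a^* \act E_sK_s^{-1}$, which is the required identity $(a \act h)^* = a^* \act S(h)^*$.
For $j \neq s$ we have $\xi \act E_j = 0$ and $\eta \act F_j = 0$. Hence \eqref{eq:equivariance} gives $[E_j,F_s] = [E_s,F_j] = 0$.

It remains to check the Serre relations involving $F_s$, as those involving $E_s$ then follow by applying $*$.
In this paragraph we compose operators as for a right action. Then \eqref{eq:equivariance} reads
\[
D_{\zeta \act F_j} = K_j(D_\zeta F_j - F_j D_\zeta).
\]
Let $(a_{ij})$ be the Cartan matrix. Since $\xi \act F_j^{1-a_{js}} = 0$, iterating this formula gives the Serre relation which is linear in $F_s$.
As $\alpha_s$ is long, the only other case is $a_{sj} = -1$. Put $\xi' = \xi \act F_j$ and
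\[
w = \xi \ot \xi' - q_s^{-1} \xi' \ot \xi.
\]
This functional is killed by all $E_i$ with $i \neq s$. It lies in a two-dimensional weight space, in which the classical vector with this property is antisymmetric.
Hence $w \circ (\id+\sigma_{++}) = 0$.
The curvature has no $(2,0)$-part, so $\nabla^+\nabla^+ x \in \im(\id+\sigma_{++}) \ot X$. It follows that $D_{\xi'}D_\xi = q_s^{-1} D_\xi D_{\xi'}$.
Substituting $\beta D_\xi = F_sK_s$ and $\beta D_{\xi'} = K_j(q_sF_sF_j - F_jF_s)K_s$, we obtain
\[
F_s^2F_j - (q_s+q_s^{-1})F_sF_jF_s + F_jF_s^2 = 0. \qedhere
\]
\end{proof}

By \eqref{eq:equivariance} and simplicity of $V_\pm$, every $D_\zeta$ is the action of an element of $U_q(\fg)$, as described in part (3) of the theorem.

\subsection{Integrability}
We now prove part (1), which completes the proof of Theorem~\ref{thm:global}.

\begin{proof}[Proof of part (1)]
\textit{Unitarity.}
The functional $\psi\mathbb{E}$ is $U_q(\fl)$-invariant. We claim that it also vanishes on the range of each $D_\zeta$.
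For $\zeta \in V_\pm^*$, the only summand of $\cA$ which can contribute is the one spanned by $[\omega,\phi]$ with $\omega \in \Om_\mp$.
There $\mathbb{E}D_\zeta[\omega,\phi]$ is a multiple of $\imet\nabla\omega$, so the claim follows from (C1).
Thus $\psi\mathbb{E}$ is $U_q(\fg)$-invariant, and the inner product $\psi\mathbb{E}(aa'^*)$ makes $\cA$ a unitary module.

\textit{A central element.}
Let $(l_{ij})$ be the matrix over $U_q(\fg)$ obtained by evaluating the first leg of $\cR$ in the adjoint representation, using an orthonormal basis with weights $\mu_i$.
Its diagonal entries are $l_{ii} = K_{\mu_i}$.
The partial quantum trace of $\cR_{21}\cR = \cR^*\cR$ is a central element of the form
\[
Z = \sum_{i,j} p_i \, l_{ji}^* l_{ji}, \qquad p_i>0.
\]
It preserves $\cB$. It commutes with the Laplacian, since the latter is a sum of products of the operators $D_\zeta$.
By (C3) and self-adjointness of $Z$, the space $\cB$ is spanned by eigenvectors of $Z$.

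\textit{Local finiteness.}
Let $b \in \cB$ satisfy $b \act Z = \gamma b$. Then $Z$ acts by $\gamma$ on the whole module $b \act U_q(\fg)$.
By unitarity, each weight $\mu$ of this module satisfies $p_i \, q^{2(\mu_i,\mu)} \leq \gamma$ for all $i$.
The $\mu_i$ include all the roots, so only finitely many weights occur. By the triangular decomposition, $b \act U_q(\fg)$ is finite-dimensional.

The locally finite elements form a subalgebra and a submodule of $\cA$.
Since $\Om$ is spanned by $\cB \, \diff\cB$, the algebra $\cA$ is generated by $\cB$ and the spaces $D_\zeta \cB$.
So the action is locally finite on all of $\cA$, and it comes from a coaction of $\bbC_q[G]$.
An invariant element lies in $\cB$ and is killed by all $D_\zeta$, hence by $\diff$. By (C2) it is a scalar.
\end{proof}

\appendix

\section{Self-adjoint braidings}
\label{sec:KZ}

In this appendix we prove the categorical result used in Section~\ref{sec:holonomy}.
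Drinfeld proved an analogous statement for formal deformations \cite{Dri90,Dri91}.
Here positivity replaces the formal parameter, in the spirit of the vanishing lemma for Riemann--Hilbert problems with reflection symmetry \cite{Zho89}.

\begin{theorem}
\label{thm:KZ}
Let $\cC$ be a rigid C*-tensor category generated by one object and its conjugate, with a braiding such that $c_{X,Y}^* = c_{Y,X}$.
Then $\cC$ is unitarily braided equivalent to some $\cD(K,z,t)$, and the generator corresponds to a faithful representation of $K$.
\end{theorem}

We may assume that $\cC$ is strict. Write the polar decomposition as $c_{X,Y} = s_{X,Y} \exp(t_{X,Y})$.
Both factors are natural, and
\[
s_{Y,X}s_{X,Y} = \id, \qquad s_{X,Y}t_{X,Y} = t_{Y,X}s_{X,Y}.
\]

Fix $m \in \{3,4\}$ and simple objects $W,X_1,\dots,X_m$.
The braiding defines a local system $\cL$ on the space $Y_m$ of distinct points $z_1,\dots,z_m \in \bbC$.
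Its fibre over the real chamber $z_{\pi(1)} < \cdots < z_{\pi(m)}$ is the Hilbert space
\[
H_\pi = \Hom(W, X_{\pi(1)} \ot \cdots \ot X_{\pi(m)}),
\]
and positive half-turns act by $c$.
Complex conjugation reverses half-turns. So self-adjointness of $c$ says exactly that the inner products on the $H_\pi$ extend to a flat pairing between $\cL_z$ and $\cL_{\bar z}$.

\begin{lemma}
\label{lem:KZ}
There are a Hilbert space $H$ and self-adjoint operators $t_{ij} = t_{ji}$ on $H$ such that $\cL$ is the local system of solutions of the flat equation
\begin{equation}
\label{eq:KZ}
\diff f = \frac{1}{\pi i} \sum_{i<j} t_{ij} \, \diff\log(z_i - z_j) \, f,
\end{equation}
with the pairing $\langle f(z),f'(\bar z) \rangle$.
\end{lemma}

\begin{proof}
\textit{Extension to the boundary.}
The full twist on any group of adjacent strands is a positive operator, since it equals $b^*b$ for the half twist $b$. On all $m$ strands it is a positive scalar $e^{2\gamma}$.

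Restrict $\cL$ to the slice $z_1=0$, $z_2=1$, which is the moduli space $M_{0,m+1}$.
Its standard compactification $S$ is $\mathbb{P}^1$ or the quintic del Pezzo surface. The boundary has simple normal crossings, and its components $D_i$ correspond to collisions of groups of points.
The monodromy around $D_i$ is conjugate to a full twist times a power of $e^{2\gamma}$. So it is diagonalizable with positive eigenvalues.

Hence $\cL$ has a Deligne extension $\cE$ to $S$ whose residues $\Gamma_i$ are diagonalizable with purely imaginary eigenvalues \cite{Del70}.
This condition on the residues is preserved by duality and by complex conjugation. By uniqueness of the extension, the pairing extends to a non-degenerate pairing between $\cE_x$ and $\cE_{\bar x}$ for all $x \in S$.

\textit{Chern numbers.}
The Atiyah class of $\cE$ is given by the residues \cite[Appendix B]{EV86}.
Thus $c_1(\cE) = -\sum_i \mathrm{tr}(\Gamma_i)[D_i]$. This class is both real and imaginary, so it vanishes.
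For $m=4$, let $\cE_{i,\mu} \subset \cE|_{D_i}$ be the eigenbundle of $\Gamma_i$ with eigenvalue $\mu$. Restricting the Atiyah class to $D_i$ gives
\[
\deg \cE_{i,\mu} = -\sum_j \mathrm{tr}(\Gamma_j|_{\cE_{i,\mu}}) \, D_i \cdot D_j,
\]
which vanishes for the same reason. Consequently
\[
2\,\mathrm{ch}_2(\cE) = \sum_{i,j} \mathrm{tr}(\Gamma_i\Gamma_j) \, D_i \cdot D_j = -\sum_{i,\mu} \mu \deg\cE_{i,\mu} = 0.
\]
In both cases the Riemann--Roch theorem gives $\chi(\cE) = \mathrm{rank}\,\cE$.

\textit{Triviality.}
For $m=4$, let $f$ be a section of $\cE^* \ot K_S$, where $K_S$ is the canonical bundle.
Then $x \mapsto \langle f(x),f(\bar x) \rangle$ is a holomorphic section of $K_S^2$, so it is zero.
The pairing is positive definite at the real points of $M_{0,5}$. Hence $f$ vanishes at these points, and therefore everywhere.
By Serre duality $H^2(S,\cE) = 0$. So in both cases $\dim H \geq \mathrm{rank}\,\cE$, where $H = H^0(S,\cE)$.

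For $f,f' \in H$ the function $\langle f(x),f'(\bar x) \rangle$ is holomorphic on $S$, hence constant. Evaluating at real points shows that this constant defines an inner product on $H$.
In particular a non-zero section has no zeros. It follows that $\cE$ is the trivial bundle with fibre $H$.

In this trivialization the connection is given by a matrix of global logarithmic one-forms. These forms are spanned by $\diff\log((z_i-z_j)/(z_2-z_1))$.
Now $Y_m \cong \bbC \times \bbC^\times \times M_{0,m+1}$, and adding the scalar form $(\gamma/\pi i)\,\diff\log(z_2-z_1)$ recovers $\cL$ on $Y_m$.
This gives \eqref{eq:KZ}. The $t_{ij}$ are self-adjoint because the pairing is flat.
\end{proof}

\begin{lemma}
\label{lem:unique}
For self-adjoint matrices $a$ and $b$, there is at most one unitary $U = U(a,b)$ with $U\,\Phi(a,U^{-1}bU) = 1$.
\end{lemma}

\begin{proof}
Given such a $U$, consider the solution $G_0$ of \eqref{eq:fuchs} for the pair $(a,U^{-1}bU)$.
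It behaves like $x^{a/\pi i}$ at $0$ and like $U^{-1}(1-x)^{b/\pi i}$ at $1$, so its monodromy does not depend on $U$.
If $\tilde G_0$ corresponds to a second choice $\tilde U$, then $\tilde G_0 G_0^{-1}$ is an entire function. It takes the value $1$ at $0$ and the value $\tilde U^{-1}U$ at $1$.
It is bounded, since the residues at infinity are skew-adjoint. Hence it is constant, and $U = \tilde U$.
\end{proof}

By uniqueness, $U(a,b)$ commutes with every unitary that commutes with $a$ and $b$, so it lies in the algebra they generate.
It is therefore compatible with direct sums, invariant subspaces and intertwiners. Also $U(a,0) = U(0,b) = 1$.

\begin{proof}[Proof of Theorem~\ref{thm:KZ}]
\textit{Asymptotic zones.}
Let $\beta$ be an ordering $\pi$ of $X_1,\dots,X_m$ together with a complete bracketing. For blocks $A$ and $B$, put $t_{AB} = \sum_{i \in A, j \in B} t_{ij}$.
Equation \eqref{eq:KZ} has a unique fundamental solution on the chamber of $\pi$ which is asymptotic, in the zone described by $\beta$, to $\prod (z_B - z_A)^{t_{AB}/\pi i}$.
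Here the product runs over the bracketed pairs $(AB)$, and $z_A$ is any point of $A$.
This solution is unitary on the chamber, so it defines a unitary $\iota_\beta: H \to H_\pi$.

We use the two standard properties of these solutions \cite{Dri90,Dri91}. They apply because all residues have imaginary spectrum, so that there are no resonances.
Let $\beta'$ be obtained from $\beta$ by a move $(AB)C \to A(BC)$, and $\beta''$ by a move $(AB) \to (BA)$. Then
\begin{equation}
\label{eq:zones}
\iota_{\beta'}^{-1}\iota_\beta = \Phi(t_{AB},t_{BC}), \qquad c_{A,B}\,\iota_\beta = \iota_{\beta''}\exp(t_{AB}).
\end{equation}
Here a block also stands for the tensor product of its objects, and morphisms act on $H_\pi$ by composition.
Applying the second identity twice and taking logarithms gives
\begin{equation}
\label{eq:transport}
\iota_\beta \, t_{AB} \, \iota_\beta^{-1} = t_{A,B}, \qquad \iota_{\beta''}\iota_\beta^{-1} = s_{A,B}.
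\end{equation}
The first identity of \eqref{eq:zones} then says that
\begin{equation}
\label{eq:alpha}
\iota_{\beta'}\iota_\beta^{-1} = U(t_{A,B} \ot \id, \id \ot t_{B,C}).
\end{equation}

\textit{A symmetric category.}
By \eqref{eq:alpha} for $m=3$, the unitary
\[
\alpha_{X,Y,Z} = U(t_{X,Y} \ot \id, \id \ot t_{Y,Z}) \in \End(X \ot Y \ot Z)
\]
exists for simple objects, and hence for all objects. It is natural, and it is the identity if one of the objects is the unit.

Consider the pentagon diagram for $\alpha$ and the hexagon diagrams for $(\alpha,s)$, for simple objects, and apply $\Hom(W,-)$.
By \eqref{eq:transport} and \eqref{eq:alpha}, the edge from a vertex $\beta_1$ to a vertex $\beta_2$ is $\iota_{\beta_2}\iota_{\beta_1}^{-1}$. So these diagrams commute.
We obtain a symmetric C*-tensor category $\cC^0 = (\cC,\ot,\alpha,s)$.

It has the same morphism spaces as $\cC$, and $\dim\End(X^{\ot k})$ grows at most exponentially in any rigid C*-tensor category.
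Hence $\cC^0$ is rigid by the Etingof--Penneys theorem.
By the Doplicher--Roberts theorem it is $\Rep K$ with $\mathrm{flip}_z$. The generator is a faithful representation, so $K$ is a Lie group.

\textit{The tensor $t$.}
By \eqref{eq:transport} for $m=3$, in $\cC^0$ we have
\[
t_{X,Y \ot Z} = t_{12} + t_{13}, \qquad t_{X \ot Y,Z} = t_{13} + t_{23}.
\]
The grading plays no role here, since by naturality $t$ commutes with $z$ in each leg.
A natural endomorphism of the forgetful functor of $\Rep K$ which satisfies the Leibniz rule is given by an element of $\fk_\bbC$.
Applying this in each variable gives $t \in \fk_\bbC \ot \fk_\bbC$.
This tensor is $K$-invariant and symmetric. Being self-adjoint, it lies in $\fk \ot \fk$.

Finally, the defining equation of $U$ says that the associator of $\cC$ is $\alpha \circ \Phi(t_{12},t_{23})$, and the braiding of $\cC$ is $s \circ e^t$. Thus $\cC \simeq \cD(K,z,t)$.
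\end{proof}

\begin{remark}
\label{rem:sign}
Suppose that the braid group acts on a subobject $W \subset X^{\ot k}$ by the sign character.
Then all the $t_{A,B}$ vanish on $W$, so all the associators $\alpha$ act trivially on it.
Hence in $\cC^0$ the symmetric group acts on $W$ by the sign character, and $t_{12}$ acts by zero.
\end{remark}

\end{document}
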